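\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs,a4wide}
\usepackage[colorlinks, citecolor=blue, linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\SS{{\mathbb S}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\TT{{\mathbb T}}
\def\cZ{\mathcal{Z}}
\def\Mone{\mathscr{M}_{1}}
\def\eps{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Critical metrics on five-manifolds]{Every closed five-manifold carries a critical metric\\ for Berger's quadratic functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed five-dimensional manifold, orientable or not, admits a smooth Riemannian metric which is critical for the functional $\int(|Rm|^{2}-4|Ric|^{2}+R^{2})\,dV$ among metrics of unit volume. The metrics we construct have vanishing Lanczos--Lovelock tensor, and such metrics are dense in measure in the space of all metrics. The proof combines a flexibility theorem for metrics foliated by flat totally geodesic hypersurfaces, the homotopy theory of flat bundles, and an explicit four-dimensional solution which carries the first Pontryagin class.
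\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $M^{n}$ be a closed smooth manifold and let $\Mone(M^{n})$ be the space of its Riemannian metrics of volume one. Following Berger~\cite{berger}, one looks for distinguished metrics among the critical points on $\Mone(M^{n})$ of the quadratic functionals
$$
\mathcal{F}_{t,s}\,=\,\int |Ric|^{2}\,dV+t\int R^{2}\,dV+s\int|Rm|^{2}\,dV\,.
$$
Behind this program is Thom's question of whether every closed manifold has a best metric (see~\cite{lebrun}). The basic existence problem is therefore to find a functional which has a critical point on \emph{every} closed manifold of a given dimension.

Much of the literature concerns rigidity: under suitable curvature assumptions a critical metric has to be Einstein, see for instance~\cite{lam,gv1,catino}. The known existence results mostly concern special manifolds, such as homogeneous spaces or connected sums of Einstein manifolds~\cite{besse,gv2}. General existence is open both for Einstein metrics in dimension $n\geq 5$ and for Bach-flat metrics in dimension four, although no obstruction is known in either case~\cite{via,bd}. The results of~\cite{cmmp,bd} do hold on all closed four-manifolds, but there the functional is varied only within a conformal class.

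In~\cite[Section 7]{berger} Berger singled out the functional
$$
\mathcal{G}\,=\,-4\,\mathcal{F}_{-\frac14,-\frac14}\,=\,\int\big(|Rm|^{2}-4|Ric|^{2}+R^{2}\big)\,dV\,,
$$
whose Euler--Lagrange equation is of second order. It vanishes if $n=3$ and is topological if $n=4$, so five is the first dimension in which there is an equation to solve. Its critical points are also called $4$-Einstein metrics. They include irreducible symmetric spaces and harmonic spaces~\cite{patterson}, and products of three-manifolds with flat tori; for rigidity near space forms see~\cite{cls}. The problem of classifying them is raised in~\cite[Section 6]{catino}, following Berger. Labbi~\cite[Section 4.2]{labbi} suggested that the condition might be too weak to restrict the topology. We prove that this is the case in dimension five.

\begin{teo}\label{t-main}
Every closed smooth manifold $M^{5}$ admits a smooth metric which is critical for $\mathcal{G}$ on $\Mone(M^{5})$. More precisely, it admits a smooth metric satisfying
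\begin{equation}\label{e-lanczos}
R_{ikpq}R_{jkpq}-2R_{ikjl}R_{kl}-2R_{ik}R_{jk}+R\,R_{ij}\,=\,\frac14\big(|Rm|^{2}-4|Ric|^{2}+R^{2}\big)\,g_{ij}\,.
\end{equation}
\end{teo}

No assumption is made on orientability, on the fundamental group or on characteristic classes. In dimension five, \eqref{e-lanczos} is equivalent to the vanishing of Thorpe's $4$-sectional curvature~\cite{thorpe}. It is the analogue of the equation $Ric=0$ in dimension three, which can be solved on only ten closed manifolds. The second result shows that no classification of the critical metrics can be expected without further assumptions.

\begin{teo}\label{t-dense}
Let $(M^{5},g)$ be a closed Riemannian manifold and let $\eps>0$. There is a smooth solution $g'$ of~\eqref{e-lanczos} such that $|g'-g|_{g}<\eps$ outside a set whose volume is less than $\eps$ for both $g$ and $g'$.
\end{teo}

\begin{rem}
Equation~\eqref{e-lanczos} is a determined system modulo diffeomorphisms, but it is not elliptic at our solutions. They contain flat open sets, lie in infinite-dimensional families, and have critical value zero. Local solutions of Lovelock equations containing arbitrary functions are known in the physics literature~\cite{wheeler}; the problem solved here is the global one. Our method gives no information on the elliptic functionals $\mathcal{F}_{t,s}$.
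\end{rem}

The proof has three parts. Metrics of the local form $dy_{1}^{2}+\dots+dy_{4}^{2}+f^{2}dz^{2}$, with $f>0$ arbitrary, solve~\eqref{e-lanczos}. In Sections~\ref{s-ext} and~\ref{s-tubes} we reduce the construction of such metrics to a lifting problem for the tangent bundle. In Section~\ref{s-bundles} we show that the torsion part of this problem can always be solved. What remains is the first Pontryagin class, a genuine obstruction, since these metrics have zero Pontryagin form. In Sections~\ref{s-block} and~\ref{s-proof} we remove it by inserting solutions of a second kind along a loop dual to $p_{1}(M)$.

Several ideas are adapted from other subjects. Section~\ref{s-ext} is modelled on the wrinkles of Eliashberg and Mishachev~\cite{em1} and on Thurston's filling of holes~\cite{thurston}. Making a bundle flat away from a small set is in the spirit of the Mather--Thurston theorems (see~\cite{freedman}). Section~\ref{s-bundles} builds on Milnor's comparison of a Lie group with its underlying discrete group~\cite{milnor}. The use of dilations in Section~\ref{s-proof} comes from the theory of scissors congruences~\cite{dupont}.

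\section{The Euler--Lagrange equation for $\mathcal{G}$}\label{s-euler}

In this section we describe the two kinds of local solutions that will be used. By~\cite{berger,lovelock}, the gradient of $\mathcal{G}$ is a constant multiple of the Lanczos--Lovelock tensor
$$
L^{i}_{j}\,=\,\delta^{\,i\,i_{1}i_{2}i_{3}i_{4}}_{j\,j_{1}j_{2}j_{3}j_{4}}\,R_{i_{1}i_{2}}{}^{j_{1}j_{2}}R_{i_{3}i_{4}}{}^{j_{3}j_{4}}\,,
$$
and~\eqref{e-lanczos} is the equation $L=0$. This equation is scale invariant, so each solution can be rescaled to a critical point on $\Mone(M)$.

We call a metric \emph{laminar} if near each point it can be written as
$$
g\,=\,dy_{1}^{2}+\dots+dy_{n-1}^{2}+\alpha^{2}\,,\qquad \alpha\wedge d\alpha=0\,.
$$
By the Frobenius theorem, this means that $g=|dy|^{2}+f(y,z)^{2}dz^{2}$ in suitable coordinates. No compatibility is required between different charts. Flat metrics are laminar.

\begin{lemma}\label{l-sol}
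The tensor $L$ vanishes for laminar metrics. It also vanishes for Riemannian products $K^{4}\times\SS^{1}$, if the Euler form of $K$ is identically zero.
\end{lemma}

\begin{proof}
In the coframe $dy_{1},\dots,dy_{n-1},f\,dz$, the only non-zero connection forms are $\omega^{n}_{a}=-\omega^{a}_{n}=f_{y_{a}}dz$. Hence all curvature forms are divisible by $dz$, and $\Omega^{i}_{j}\wedge\Omega^{k}_{l}=0$. The components of $L$ are linear combinations of components of these $4$-forms. For $K\times\SS^{1}$, a non-zero term in $L$ must have $\{i_{1},\dots,i_{4}\}=\{j_{1},\dots,j_{4}\}=\{1,2,3,4\}$. These terms add up to a multiple of the Gauss--Bonnet integrand of $K$.
\end{proof}

\section{Extension of laminar metrics}\label{s-ext}

This section deals with manifolds whose tangent bundle is flat. All immersions are equidimensional, and $g_{0}$ denotes the Euclidean metric of $\RR^{n}$, $n\geq3$. A trigonometric polynomial is a finite sum of functions $c\cos(\langle v,y\rangle+c')$.

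\begin{lemma}\label{l-ambient}
Let $\Phi$ be an invertible affine map of $\RR^{n}$, or a shear $\Phi(y,z)=(y,z+P(y))$ with $P$ a trigonometric polynomial on $\RR^{n-1}$. For every immersion $u:\Sigma\times[0,1]\to\RR^{n}$ there is a laminar metric equal to $u^{*}g_{0}$ near $\Sigma\times\{0\}$ and to $(\Phi\circ u)^{*}g_{0}$ near $\Sigma\times\{1\}$.
\end{lemma}

\begin{proof}
The diffeomorphisms $\Phi$ for which the conclusion holds for every $u$ form a group, as one sees by subdividing or reversing the interval. This group contains the isometries. It also contains $(y,z)\mapsto(y,k(z))$ for every diffeomorphism $k$ of $\RR$: writing $u=(y,z)$, take the metric
$$
|dy|^{2}+\big(1-\beta+\beta\,k'(z)^{2}\big)dz^{2}\,,
$$
where $\beta$ is a cut-off function on the interval. Thus it contains all invertible affine maps. If $|\psi'|\leq1/2$, put
$$
A(x)=(x_{1}+\psi(x_{1}),x_{2},\dots,x_{n})\,,\qquad B(x)=(x_{1},\dots,x_{n-1},x_{n}+x_{1})\,.
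$$
Then $A^{-1}BAB^{-1}$ is the shear $x_{n}\mapsto x_{n}+\psi(x_{1})$. Every shear in the statement is a composition of rotated copies of these.
\end{proof}

\begin{lemma}\label{l-hole}
Let $B\subset\RR^{n-1}$ be open and let $Q=B\times(-\delta,\delta)$, with coordinates $(y,\sigma)$. Let $z_{\pm}$ be smooth functions on $Q$ with $\partial_{\sigma}z_{\pm}>0$, which agree when $y$ is outside a compact set $C\subset B$. Then there is a laminar metric on $Q$ which, outside a compact set, equals $|dy|^{2}+dz_{\pm}^{2}$ on $\{\pm\sigma\geq0\}$.
\end{lemma}

\begin{proof}
Choose an open set $B'$ with $C\subset B'\Subset B$, and a smooth compact domain $D\subset Q$ containing $\overline{B'}\times[-\delta/2,\delta/2]$ in its interior. By the Stone--Weierstrass theorem there is a trigonometric polynomial $P$ with
$$
z_{-}(y,-\delta/4)<P(y)<z_{-}(y,\delta/4)\qquad\hbox{on }\overline{B'}\,.
$$
Near $\partial D$ the functions $z_{\pm}$ fit together to a smooth function $z$, and $(y,z)$ is an immersion. By Lemma~\ref{l-ambient}, we can pass from $(y,z)$ to $(y,z-P)$ across a thin collar of $\partial D$. So it is enough to treat the functions $z_{\pm}-P$ over $B'$.

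Use $\zeta=z_{-}-P$ as vertical coordinate. For small $\eps$, the slab $\{y\in B',\,|\zeta|\leq\eps\}$ is a product and lies in $\{|\sigma|<\delta/4\}$. Write $z_{+}-P=\zeta+\psi$, so that $1+\psi_{\zeta}>0$. Let $\beta$ be a cut-off function, equal to $0$ near $(-\infty,0]$ and to $1$ near $[\eps,\infty)$. Define $w$ by
$$
w_{\zeta}=1+\beta(\zeta)\psi_{\zeta}>0\,,\qquad w=\zeta+\psi\quad\hbox{for }\zeta\geq\eps\,.
$$
Near $\zeta=0$ we have $w=\zeta+\psi_{0}(y)$, with $\psi_{0}$ supported in $C$. Set
$$
\alpha=d\zeta+\beta(\zeta+\eps)\,d\psi_{0}\quad\hbox{for }\zeta\leq0\,,\qquad\alpha=dw\quad\hbox{for }\zeta\geq0\,.
$$
Then $\alpha$ is smooth, $\alpha(\partial_{\zeta})>0$ and $\alpha\wedge d\alpha=0$. The metric $|dy|^{2}+\alpha^{2}$ has the required form outside $C\times[-\delta/4,\delta/4]$.
\end{proof}

\begin{lemma}\label{l-reg}
Let $\Sigma^{n-1}$ be closed and let $u,v:\Sigma\times[-1,1]\to\RR^{n}$ be regularly homotopic immersions. There is a laminar metric equal to $u^{*}g_{0}$ near $\Sigma\times\{-1\}$ and to $v^{*}g_{0}$ near $\Sigma\times\{1\}$.
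\end{lemma}

\begin{proof}
Let $s$ be the coordinate on $[-1,1]$. Call $u$ and $v$ equivalent if, for all $-1<a<b<1$, there is a laminar metric equal to $u^{*}g_{0}$ for $s\leq a$ and to $v^{*}g_{0}$ for $s\geq b$, and another one with $u$ and $v$ exchanged. This is an equivalence relation, and it suffices to show that its classes are $C^{1}$-open.

Fix $u$. Cover $\Sigma\times[-1,1]$ by finitely many small boxes $U\times I$. For each box choose a basis of unit vectors $e$ of $\RR^{n}$ such that $\pi_{e}\circ u$ embeds every slice $\overline{U}\times\{s\}$, $s\in\overline I$, where $\pi_{e}$ is the orthogonal projection along $e$. This property persists for $C^{1}$-nearby maps. By a partition of unity, every $v$ close to $u$ is reached from $u$ in finitely many steps
$$
v_{+}=v_{-}+\psi\,e\,,
$$
with $v_{\pm}$ close to $u$ and $\psi$ supported in one box. Consider such a step and choose $s_{0}\in(a,b)$. If $s_{0}\notin I$, then $v_{+}=v_{-}$ near $\{s=s_{0}\}$ and there is nothing to do. Otherwise $y=\pi_{e}\circ v_{\pm}$ and $\sigma=s-s_{0}$ are coordinates near $\overline U\times\{s_{0}\}$. Lemma~\ref{l-hole} then applies to $z_{\pm}=\langle v_{\pm},e\rangle$, after possibly changing the sign of $e$.
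\end{proof}

We use two standard facts from~\cite{em2}. The \emph{holonomic approximation theorem} says that a section of a $1$-jet bundle, defined near a polyhedron of positive codimension, can be uniformly approximated by the $1$-jet of a section near a $C^{0}$-small isotopic copy of the polyhedron. It holds relative to a closed set near which the given section is already a $1$-jet. The \emph{Hirsch--Po\'enaru theorem} says that two immersions of a compact connected manifold with non-empty boundary are regularly homotopic if their differentials are homotopic through bundle isomorphisms.

If $\mathcal{E}$ is a bundle of Euclidean affine spaces with a connection, the derivative $\nabla u$ of a section is a $1$-form with values in the underlying vector bundle $\vec{\mathcal{E}}$. If the connection is flat and $\nabla u$ is an isomorphism, then $|\nabla u|^{2}$ is a flat metric.

\begin{prop}\label{p-flat}
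Let $\mathcal{E}$ be a flat bundle of Euclidean affine spaces over a manifold $X^{n}$, and let $\Psi:TX\to\vec{\mathcal{E}}$ be an isomorphism. Suppose that $\Psi=\nabla u_{0}$ outside a compact set, for some section $u_{0}$. Then $X$ has a laminar metric equal to $|\nabla u_{0}|^{2}$ outside a compact set.
\end{prop}

\begin{proof}
Triangulate $X$. By holonomic approximation, after an isotopy of the triangulation, $u_{0}$ extends to a section $u$ defined outside finitely many disjoint balls, with $\nabla u$ uniformly close to $\Psi$. Enlarge each ball slightly and trivialize $\mathcal{E}$ over it. On a spherical shell near its boundary, $u$ is an immersion into $\RR^{n}$. Its differential is homotopic to $\Psi$, which is defined on the whole ball. Hence $u$ is regularly homotopic on the shell to the restriction of an embedding of the ball, and Lemma~\ref{l-reg} fills in the ball.
\end{proof}

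\section{Tubes and walls}\label{s-tubes}

Here we extend Proposition~\ref{p-flat} by allowing two kinds of defects in the flat bundle. From now on $n=5$. Let $G$ be the group of isometries of $\RR^{5}$. The group $G$ and its subgroups carry the discrete topology, and $X_{hH}$ denotes the Borel construction of an $H$-space $X$.

Let $S=[-1,1]^{2}$, with coordinates $(s,\vartheta)$, and let
$$
\mu\,=\,\big(1+\chi(s)\kappa(\vartheta)\big)\,d\vartheta\,.
$$
Here $\chi\geq0$ equals $1$ near $-1$ and $0$ near $1$, while $\kappa\geq0$ is even, has compact support in $(-1,1)$ and has integral $\pi$. Let $J$ generate the rotations of the $(y_{1},y_{2})$-plane, with $Je_{1}=e_{2}$. The connection $\nabla=d+\mu J$ on $S\times\RR^{5}$ is flat near $\partial S$, with holonomy
$$
\rho=\operatorname{diag}(-1,-1,1,1,1)\,.
$$
Let $H\subset G$ be generated by the isometries of the $(y_{3},y_{4},y_{5})$-space, acting trivially on $S$, and by the reflection $y_{2}\mapsto-y_{2}$, acting on $S$ by $\vartheta\mapsto-\vartheta$. The connection is $H$-invariant. So its restriction to $\partial S$ defines a map $(\partial S)_{hH}\to BG$, and we put
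$$
Y\,=\,BG\cup_{(\partial S)_{hH}}S_{hH}\,.
$$

Next let $\Phi_{1},\dots,\Phi_{4}$ be linear maps of $\RR^{5}$, each of which multiplies a line in $\RR^{3}\times\{0\}$ by a positive number and fixes its orthogonal complement. They will be specified in Section~\ref{s-block}. Let $G_{i}\subset G$ consist of the isometries whose linear part preserves the $i$-th line. Conjugation by $\Phi_{i}$ maps $G_{i}$ to itself and does not change linear parts. Take five copies $Y_{0},\dots,Y_{4}$ of $Y$. For each $i$, attach a cylinder $BG_{i}\times[0,1]$ to $Y_{i-1}$ by the inclusion and to $Y_{i}$ by conjugation with $\Phi_{i}$. Call the resulting space $\cZ$.

The linear parts define a vector bundle $\eta$ of rank five on $\cZ$, hence a map $\cZ\to BO(5)$. The conjugates of $\rho$ generate the group of orientation-preserving isometries. Therefore $\pi_{1}\cZ=\ZZ/2$, and the universal cover $\tilde\cZ$ is obtained by replacing all groups with their orientation-preserving subgroups.

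By transversality, a map $\varphi:X^{5}\to\cZ$ is described, up to homotopy, by a decomposition of $X$ into the following pieces:
\begin{itemize}
\item[(i)] \emph{tubes}, which are $S$-bundles associated with principal $H$-bundles over three-manifolds;
\item[(ii)] \emph{walls} $W\times[0,1]$, with a principal $G_{i}$-bundle over $W$;
\item[(iii)] the remaining part, which carries a principal $G$-bundle.
\end{itemize}
The tubes and walls are disjoint and transverse to $\partial X$, and the bundles are identified along the interfaces as in the definition of $\cZ$. We let adjacent pieces overlap slightly. Each piece carries a bundle of Euclidean affine spaces with a connection, which is flat except in the tubes.

A \emph{development} is a choice of a section $u$ over each piece, with $\nabla u$ an isomorphism, subject to two conditions. First, the sections agree on the overlaps, except that $u$ is replaced by $\Phi_{i}u$ when leaving a wall through $W\times\{1\}$. Second, on a tube $u=(y_{1},0,y_{3},y_{4},y_{5})$, where the $y_{j}$ do not depend on $\vartheta$ and $y_{1}>0$.

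A development defines a metric, namely
$$
(1-\beta)|\nabla u|^{2}+\beta\,|\Phi_{i}\nabla u|^{2}\quad\hbox{on a wall}\,,\qquad|\nabla u|^{2}\quad\hbox{elsewhere}\,,
$$
where $\beta$ is a fixed cut-off function on $[0,1]$. This metric is laminar. For walls this is clear, and on a tube
$$
|\nabla u|^{2}=dy_{1}^{2}+dy_{3}^{2}+dy_{4}^{2}+dy_{5}^{2}+y_{1}^{2}\mu^{2}\,.
$$
A development also defines an isomorphism $\Psi:TX\to\varphi^{*}\eta$. It is given by $\nabla u$, interpolated linearly to $\Phi_{i}\nabla u$ across each wall.

We call any pair $(\varphi,\Psi)$, with $\Psi:TX\to\varphi^{*}\eta$ an isomorphism, a \emph{formal structure}. Equivalently, it is a homotopy lift to $\cZ$ of the classifying map of $TX$.

\begin{prop}\label{p-real}
Let $X^{5}$ be compact. Suppose that the formal structure of a development given near $\partial X$ extends to $X$. Then the metric of that development extends from a neighbourhood of $\partial X$ to a laminar metric on $X$.
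\end{prop}

\begin{proof}
All deformations below are fixed near $\partial X$. Consider a tube over $V^{3}$. The $e_{2}$-component of $\Psi$ and $d\vartheta\otimes e_{2}$ are nowhere vanishing sections of the same bundle of rank five, and they are positively proportional near $\partial X$. Since $\dim V=3$ and $\SS^{4}$ is $3$-connected, we can deform $\Psi$ to make them positively proportional on the whole tube.

The other four components of $\Psi$ now identify the tangent bundle of the hypersurface $\Omega=\{\vartheta=0\}$ with the flat bundle with fibre coordinates $(y_{1},y_{3},y_{4},y_{5})$. Apply holonomic approximation along $V\subset\Omega$, starting from a section with $y_{1}>0$. Then compress $\Omega$ by an isotopy into the resulting neighbourhood. We get a section $y$ over $\Omega$ with $y_{1}>0$, whose derivative is an isomorphism homotopic to the given one. Extend $y$ constantly in $\vartheta$. This gives a development on the tube, with $\nabla u$ homotopic to $\Psi$.

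On a wall $W\times[0,1]$, holonomic approximation along $W$ and the same compression give a section with $\nabla u$ homotopic to $\Psi$. Extend these homotopies of $\Psi$ to $X$, and apply Proposition~\ref{p-flat} to the interior of the remaining part.
\end{proof}

\section{Bundles with vanishing rational Pontryagin classes}\label{s-bundles}

The aim of this section is to lift to $\cZ$ the torsion part of $BO(5)$. Let $T$ be the homotopy fibre of
$$
(p_{1},p_{2}):BSO(5)\longrightarrow K(\QQ,4)\times K(\QQ,8)\,.
$$
It is simply connected and rationally acyclic, and the projection $T\to BSO(5)$ is an $\FF_{p}$-homology equivalence for every prime $p$. Let $P$ be Quillen's plus construction on $BSO(5)^{\delta}$, where $\delta$ denotes the discrete topology. It is simply connected and has a natural map $q:P\to BSO(5)$. Finally let $\Pi\cong(\ZZ/2)^{2}$ be generated by $\rho$ and
$$
\rho'=\operatorname{diag}(1,-1,-1,1,1)\,.
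$$

We recall a theorem of Jackowski, McClure and Oliver~\cite[Section 1]{jmo}. A compact Lie group is $p$-toral if it is an extension of a finite $p$-group by a torus. A $p$-toral subgroup $A$ of a compact Lie group $C$ is $p$-stubborn if $N(A)/A$ is finite and has no non-trivial normal $p$-subgroup. Every $p$-toral subgroup lies in a maximal one, and this is $p$-stubborn. The category $\mathcal{R}_{p}$ of orbits $C/A$, with $A$ $p$-stubborn, is equivalent to a finite category. The theorem states that
$$
\hocolim_{\mathcal{R}_{p}}\,(C/A)_{hC}\longrightarrow BC
$$
is an $\FF_{p}$-homology equivalence.

\begin{prop}\label{p-lift}
There is a map $j:T\to P$ such that $q\circ j$ is homotopic to the projection, and such that the natural map $B\Pi\to P$ factors through $j$ up to homotopy.
\end{prop}

\begin{proof}
Take $C=SO(5)$. Let $Z_{p}$ be the same homotopy colimit, formed with the discrete group $C^{\delta}$ and the discrete sets $C/A$. It maps to $BC^{\delta}$. If $A$ is $p$-toral of dimension $k$, the homotopy fibre of $BA^{\delta}\to BA$ is $K(\RR^{k},1)$, with $\RR^{k}$ discrete. This space is $\FF_{p}$-acyclic. Hence the composite
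$$
Z_{p}\longrightarrow BC^{\delta}\longrightarrow P\longrightarrow BC
$$
is an $\FF_{p}$-homology equivalence. After $p$-completion we obtain a homotopy section $s_{p}:BC^{\wedge}_{p}\to P^{\wedge}_{p}$ of $q$, which factors through $(Z_{p})^{\wedge}_{p}$.

Put $\hat P=\prod_{p}P^{\wedge}_{p}$. Since $P$ is simply connected, it is the homotopy pull-back of $\hat P\to\hat P_{\QQ}\leftarrow P_{\QQ}$, by~\cite{ddk}. The sections $s_{p}$ give a map $T\to\hat P$. It becomes null-homotopic in $\hat P_{\QQ}$, because $T$ is rationally acyclic. So it lifts to a map $j:T\to P$.

The group $\Pi$ lies in a $2$-stubborn subgroup, so the natural map $\iota:B\Pi\to P$ factors through $Z_{2}$. Therefore $s_{2}\,q\,\iota\simeq\iota$ in $P^{\wedge}_{2}$. Lift $q\iota$ to $i:B\Pi\to T$. Then $j\,i$ and $\iota$ are homotopic in $P_{2}^{\wedge}$. They are homotopic in $P$ as well, since the spaces of pointed maps from $B\Pi$ to $P_{\QQ}$, to $\hat P_{\QQ}$ and to $P^{\wedge}_{p}$, for $p$ odd, are contractible.

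Lastly, $q\circ j$ lifts to a map $e:T\to T$. It is a homology equivalence with coefficients in $\QQ$ and in every $\FF_{p}$, hence a homotopy equivalence. Replace $j$ by $j\circ e^{-1}$.
\end{proof}

We have $O(5)=SO(5)\times\{\pm1\}$. The inclusion $BO(5)^{\delta}\subset Y_{0}\subset\cZ$ kills the perfect subgroup $SO(5)$ of the fundamental group. By the universal property of the plus construction, it extends to $P\times B\ZZ/2$, compatibly with the maps to $BO(5)$. Thus we get a map
\begin{equation}\label{e-j}
T'=T\times B\ZZ/2\longrightarrow\cZ
\end{equation}
over $BO(5)$. Here $T'\to BO(5)$ is the homotopy fibre of the rational classes $(p_{1},p_{2})$.

Let $F$ and $F'$ be the homotopy fibres of $\cZ\to BO(5)$ and of $T'\to BO(5)$. By~\eqref{e-j}, the map $\pi_{2}\cZ\to\pi_{2}BO(5)$ is onto, so $F$ is simply connected. Moreover $F'\simeq K(\QQ,3)\times K(\QQ,7)$, and $p_{1}$ identifies $\pi_{3}F'=\pi_{4}(BO(5),T')$ with $\QQ$.

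\section{A four-dimensional block with vanishing Euler form}\label{s-block}

In this section we construct the solution which carries the first Pontryagin class. Consider metrics $g_{\Sigma}+h$ on $\Sigma\times\TT$. Here $(\Sigma,g_{\Sigma})$ is an oriented surface, $\TT$ is a two-torus with linear coordinates $(\theta,\phi)$, and $h$ is a family of constant metrics on $\TT$ parametrized by $\Sigma$. Define a symmetric tensor and a $1$-form on $\Sigma$ by
$$
\gamma(v,v)\,=\,\frac{\det(\partial_{v}h)}{4\sqrt{\det h}}\,,\qquad(\curl\gamma)_{k}\,=\,\nabla_{1}\gamma_{2k}-\nabla_{2}\gamma_{1k}\,,
$$
the latter in an oriented orthonormal frame.

\begin{lemma}\label{l-toric}
The Euler form of $g_{\Sigma}+h$ is a constant multiple of $d(\curl\gamma)\wedge d\theta\wedge d\phi$.
\end{lemma}

\begin{proof}
Take orthonormal coframes $e^{1},e^{2}$ on $\Sigma$ and $e=(e^{3},e^{4})$ on the fibres, the latter invariant under $\TT$. Let $A_{i}$ be the symmetric matrix of $\frac12h^{-1}\partial_{i}h$ in this frame. The off-diagonal connection forms are $\omega^{\alpha}_{i}=a_{i}^{\alpha}$, where $a_{i}=A_{i}e$, $i=1,2$ and $\alpha=3,4$. The block diagonal part $D$ of the connection is pulled back from $\Sigma$, so its Euler form is zero. In the transgression formula between $D$ and the Levi-Civita connection, the terms of odd degree in $a$ vanish. Hence the Euler form is a constant multiple of
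$$
d\big(\epsilon^{ij}\epsilon_{\alpha\beta}\,a_{i}^{\alpha}\wedge Da_{j}^{\beta}\big)\,.
$$
Define a symmetric bilinear form by $\epsilon_{\alpha\beta}\,p^{\alpha}\wedge q^{\beta}=2\langle p,q\rangle\,d\theta\wedge d\phi$. Then $\gamma_{ij}=\langle a_{i},a_{j}\rangle$. Since $a_{i}=D_{i}e$, the difference $D_{k}a_{j}-D_{j}a_{k}$ is a multiple of $(e^{4},-e^{3})$. This is orthogonal to each $a_{i}$, because $A_{i}$ is symmetric. Consequently
$$
\epsilon^{ij}\langle a_{i},D_{k}a_{j}\rangle=\epsilon^{ij}\langle a_{i},D_{j}a_{k}\rangle=\epsilon^{ij}\nabla_{j}\gamma_{ik}=-(\curl\gamma)_{k}\,.\qedhere
$$
\end{proof}

In particular, $g_{\Sigma}$ can be chosen freely wherever $\gamma=0$. For $g_{\Sigma}=dx^{2}+N(x,r)^{2}dr^{2}$ and functions $f(x,r)$, $a(x)$, $b(x,r)$, a direct computation gives
\begin{equation}\label{e-curl}
\curl(f\,dr^{2})=\partial_{x}\Big(\frac{f}{N}\Big)dr\,,\qquad
\curl(da\,db)=-a'b_{x}N_{x}\,dr+\frac{a''b_{r}}{N}\,dx+\hbox{exact form}\,.
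\end{equation}

We also need a particular disc. Extend $\mu$ by $d\vartheta$ to the annulus $[-1,1]\times\RR/\pi\ZZ$, and let $y_{1}=s+2$. The metric $dy_{1}^{2}+y_{1}^{2}\mu^{2}$ is flat outside $S$. Its total angle is $2\pi$ on the inner side and $\pi$ on the outer side. After filling the inner side with a flat disc, it is a smoothing of the cone of angle $\pi$ by the cross-section of one tube.

A \emph{pillow} is the quotient of a flat cylinder by a point reflection, with its two cone points smoothed in this way at a small scale. It is a disc with a cylindrical collar, of any prescribed circumference. We rotate one of the two smoothings so that the frames $(e_{1},e_{2})$ of the two tubes correspond under parallel transport along an arc. Then the linear connection of the pillow has structure group $\{1,\rho\}$ outside the tubes, compatibly with both of them.

Fix a small $\tau_{0}>0$. Let $\tau(r)$ be an odd non-decreasing function with small derivative, equal to $0$ near $r=0$ and to $\tau_{0}$ for $r\geq r_{0}$. Let $\TT$ be the quotient of the $(\theta,\phi)$-plane by the lattice generated by $(2\pi,0)$ and $(\pi,\pi/\tau_{0})$, and put
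$$
h_{c}=(d\theta+c\,d\phi)^{2}+d\phi^{2}\,.
$$
For $c=\pm\tau_{0}$, the lattice is rectangular in the coordinates $(\theta+c\phi,\phi)$. We now build a metric with zero Euler form over the half-plane $\{(x,r):x\geq0\}$, with the $\theta$-circles collapsed over $x=0$.

\medskip
\noindent\emph{Step 1: the region $x\leq2$.} Choose $a(x)$, positive for $x>0$, with $a=x$ for $x\leq1/2$ and $a=1$ for $x\geq1$. Choose a smooth positive even function $N(x)$, with $N=a^{3}$ for $x\geq1/3$ and $N'/x>0$ on $[0,1/2]$. Consider
$$
g=dx^{2}+N^{2}dr^{2}+a^{2}(d\theta+\tau\,d\phi)^{2}+b(x,r)^{2}d\phi^{2}\,.
$$
Here $\gamma=da\,db-\omega\,a^{3}b^{-1}dr^{2}$, where $\omega=\tau'^{2}/4$. By~\eqref{e-curl}, the Euler form vanishes if
\begin{equation}\label{e-ode}
a''b_{r}=0\,,\qquad a'b_{x}N'+\omega\,\partial_{x}\Big(\frac{a^{3}}{bN}\Big)=0\,.
\end{equation}
For $x\geq1/3$ take $b=1$. For $x\leq1/2$ the first equation is automatic and the second one reads
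$$
\Big(\frac{N'}{x}-\frac{\omega\,x^{2}}{Nb^{2}}\Big)b_{x}\,=\,-\frac{\omega}{b}\Big(\frac{3x}{N}-\frac{x^{2}N'}{N^{2}}\Big)\,.
$$
For small $\omega$ this equation is regular up to $x=0$, and it is invariant under $x\mapsto-x$. Its solution with $b(1/2)=1$ is positive, even in $x$ and smooth in $\omega$. It equals $1$ for $x\geq1/3$, and everywhere if $\omega=0$. Hence $g$ is smooth across $x=0$. For $1\leq x\leq2$ we have $g=dx^{2}+dr^{2}+h_{\tau(r)}$.

\medskip
\noindent\emph{Step 2: the region $2\leq x\leq6$.} For $r\leq0$ keep $g=dx^{2}+dr^{2}+h_{\tau(r)}$. For $r\geq0$, let $\beta_{i}(x)=\beta(x-i-1)$, which increases from $0$ to $1$ inside $(i+1,i+2)$. Set
\begin{align*}
h&=h_{\tau}+(2\tau-\tau^{2})\beta_{1}\,d\phi^{2}-2\tau\beta_{2}\,(d\theta+d\phi)^{2}+2\tau\beta_{3}\,d\theta^{2}+\tau^{2}\beta_{4}\,d\phi^{2}\,,\\
g_{\Sigma}&=dx^{2}+\frac{dr^{2}}{\det h}\,.
\end{align*}
This $h$ is positive definite because $\tau_{0}$ is small. On the $i$-th interval, $h_{x}$ is a multiple of $\alpha_{i}^{2}$, where $\alpha_{i}$ is $d\phi$, $d\theta+d\phi$, $d\theta$, $d\phi$, respectively. The kernels of these forms are spanned by $v_{i}=\partial_{\theta}$, $\partial_{\theta}-\partial_{\phi}$, $\partial_{\phi}$, $\partial_{\theta}$. On that interval $h(v_{i},v_{i})$ is the constant $1$, $2$, $1$, $1$, respectively. Since
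$$
\det(h_{r}+c\,\alpha_{i}^{2})=\det h_{r}+c\,h_{r}(v_{i},v_{i})=\det h_{r}\,,
$$
we find that $\gamma_{xx}=\gamma_{xr}=0$ and that $\det h_{r}$ does not depend on $x$. So $\det h_{r}=-\tau'^{2}$ and
$$
\gamma=-\frac{\omega}{\sqrt{\det h}}\,dr^{2}\,.
$$
By~\eqref{e-curl}, $\curl\gamma=0$. Near $x=6$ the metric is $dx^{2}+dr^{2}+h_{-|\tau(r)|}$, which is even in $r$.

\medskip
\noindent\emph{Step 3: the region $x\geq6$.} Continue this product metric over the rectangle $[6,7]\times[-r_{0}-1,r_{0}+1]$, and identify $(7,r)$ with $(7,-r)$. The quotient is a disc with one cone point. Near that point $h$ is constant, so we may smooth $g_{\Sigma}$ there. Regard this disc as a half-disc in $\{x\geq6\}$, attached along the side $x=6$ of the rectangle. Near the rest of its boundary $h=h_{-\tau_{0}}$. Extend $h$ by this constant to the remainder of $\{x\geq6\}$. Extend $g_{\Sigma}$ arbitrarily, so that it equals $dx^{2}+dr^{2}$ outside a compact set.

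\medskip
\noindent\emph{Step 4: closing up.} For large $|r|$ we have $\gamma=0$ over $x\geq1$, so there we can deform $g_{\Sigma}$ to $dx^{2}+dr^{2}$ as $|r|$ increases. Over $x\leq1$ and $|r|>r_{0}$, the metric is the product of a three-dimensional metric with a circle. Any such product has zero Euler form. We can therefore deform it, as $|r|$ increases, to $dr^{2}$ plus the product of a pillow and a circle.

For large $x$ the metric is $dx^{2}+dr^{2}+h_{-\tau_{0}}$. Cap it off with the product of a pillow, a circle and the $r$-axis, where this pillow fills the side of the rectangular lattice orthogonal to $\partial_{\theta}$. The result is a metric with zero Euler form on $\SS^{3}\times\RR$. It is a product for $|r|\geq r_{1}$, for some $r_{1}$.

\medskip
Choose a small ball $B^{3}\subset\SS^{3}$ in the flat region just before the last cap. The \emph{block} is the four-ball
$$
K\,=\,(\SS^{3}\setminus B^{3})\times[-r_{1}-1,r_{1}+1]\,,
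$$
with corners rounded. Near $\partial K\times\SS^{1}$, the metric of $K\times\SS^{1}$ comes from a development. Indeed, it is flat except along the tubes in the four pillows, two at each end, and along the four walls given by Step 2 at the end $r>0$. These walls specify $\Phi_{1},\dots,\Phi_{4}$, numbered from the outside in. We take $y_{4}=r$, and $y_{5}$ to be the coordinate on $\SS^{1}$. The holonomy along $\partial K$ then consists of orientation-preserving isometries of $\RR^{3}\times\{0\}$, and the holonomy along $\SS^{1}$ is a translation in $y_{5}$.

Trivialize $T(K\times\SS^{1})$ by means of a trivialization of $TK$. The formal structure on the boundary becomes a map $\partial K\times\SS^{1}\to F$. We denote the class of its restriction to $\partial K$ by
$$
\xi\in\pi_{3}F\,.
$$

\section{Critical metrics on closed five-manifolds}\label{s-proof}

We now prove Theorems~\ref{t-main} and~\ref{t-dense}. First we remove the translational holonomy from the boundary of the block.

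\begin{lemma}\label{l-circle}
The map $\partial K\times\SS^{1}\to F$ is homotopic to the composition of $\xi$ with the projection to $\partial K$.
\end{lemma}

\begin{proof}
The map is a loop in $\operatorname{Map}(\SS^{3},F)$. As $F$ is simply connected, the fundamental group of this space at $\xi$ is a quotient of $\pi_{4}F$, hence abelian. So it is enough to show that the loop is a commutator.

The orientation-preserving isometries of the $(y_{4},y_{5})$-plane belong to $H$ and to every $G_{i}$. They commute with the $\Phi_{i}$ and with the holonomy along $\partial K$. The holonomy along $\SS^{1}$ is the commutator of a translation and a rotation by $\pi$ in this plane. These two isometries define a flat bundle over $\SS^{1}\vee\SS^{1}$, and so a map $\partial K\times(\SS^{1}\vee\SS^{1})\to\cZ$. Trivialize the linear plane bundle over $\SS^{1}\vee\SS^{1}$. This lifts the map to $F$. Along the commutator, the trivialization has winding number zero relative to the parallel one. Hence the commutator is the given loop.
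\end{proof}

For $\lambda\geq0$, multiplying translation parts by $\lambda$ defines an endomorphism of $G$ which preserves $H$ and the $G_{i}$. We obtain maps $m_{\lambda}$ of $\cZ$ over $BO(5)$, and hence of $F$, with $m_{\lambda}m_{\lambda'}=m_{\lambda\lambda'}$. For $\lambda>0$, the block with all lengths multiplied by $\lambda$ has class $m_{\lambda}\xi$. The class $m_{0}\xi$ records only the linear holonomy.

\begin{lemma}\label{l-weights}
The class $m_{0}\xi$ is an integral linear combination of $m_{1}\xi,m_{2}\xi,m_{3}\xi,\dots$
\end{lemma}

\begin{proof}
Consider abelian groups with an action of the $m_{\lambda}$, for $\lambda$ a positive integer. Call such a group \emph{positive} if it has a finite invariant filtration such that, on each quotient, $m_{\lambda}$ is multiplication by $\lambda^{k}$ for some $k\geq1$. This property passes to subgroups, quotients, extensions and tensor products. Since $m_{0}$ is idempotent and commutes with every $m_{\lambda}$, taking its kernel preserves exact sequences.

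The space $\tilde\cZ$ is glued from finitely many classifying spaces of groups $E\rtimes C$. Here $E$ is a real vector space, which $m_{\lambda}$ multiplies by $\lambda$, and $C$ is fixed by $m_{\lambda}$. The Lyndon--Hochschild--Serre spectral sequence of such a group has terms $H_{l}(C;\Lambda^{k}_{\QQ}E)$ for $k\geq1$, and $m_{\lambda}$ acts on them by $\lambda^{k}$. By the Mayer--Vietoris sequence, the kernel of $m_{0}$ on each $H_{l}(\tilde\cZ;\ZZ)$ is a positive $\QQ$-vector space.

Write $\pi_{2}\cZ=H_{2}(\tilde\cZ;\ZZ)=A_{0}\oplus A_{+}$, the image and the kernel of $m_{0}$. In Whitehead's exact sequence~\cite{whitehead}
$$
\Gamma(\pi_{2}\cZ)\longrightarrow\pi_{3}\cZ\longrightarrow H_{3}(\tilde\cZ;\ZZ)\longrightarrow0\,,
$$
the kernel of $m_{0}$ on the first group is $(A_{0}\otimes A_{+})\oplus\Gamma(A_{+})$. The $m_{\lambda}$ fix $A_{0}$, and $\Gamma(A_{+})$ is a quotient of $A_{+}\otimes A_{+}$ because $A_{+}$ is divisible. Thus the kernel of $m_{0}$ on $\pi_{3}\cZ$ is positive. The same is true on $\pi_{3}F$, since $m_{0}$ fixes the image of $\pi_{4}BO(5)$.

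Let $p$ be a prime. By positivity, $f(m_{p})(\xi-m_{0}\xi)=0$ for a polynomial $f(t)=\prod_{l}(t-p^{k_{l}})$ with all $k_{l}\geq1$. As $m_{p}m_{0}=m_{0}$, we get
$$
f(1)\,m_{0}\xi=f(m_{p})\,\xi\,,\qquad f(1)\equiv1\pmod p\,.
$$
The integers $k$ for which $k\,m_{0}\xi$ is a combination of the required kind form an ideal. We have shown that it is contained in no $p\ZZ$, so it contains $1$.
\end{proof}

\begin{lemma}\label{l-charge}
The class $m_{0}\xi$ is the image of $\pm1\in\QQ=\pi_{3}F'$ under the map induced by~\eqref{e-j}.
\end{lemma}

\begin{proof}
On $\partial K$ the linear holonomy is trivial outside the four solid tori $\hbox{pillow}\times\hbox{circle}$. On each of these, the linear data are pulled back from the pillow. So the map $\partial K\to\cZ$ underlying $m_{0}\xi$ factors through a two-complex $Q$. This complex is an interval, crossing the four walls, with four spheres attached. Each sphere is a pillow with its boundary collapsed.

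We claim that $Q\to\cZ$ factors through~\eqref{e-j} up to homotopy. Each sphere lies in some $Y_{i}$. After conjugation by a rotation, it factors through
$$
Y_{\Pi}=B\Pi\cup S_{h\langle\rho'\rangle}\,.
$$
This space is well defined, because the $\langle\rho'\rangle$-equivariant flat bundle on $\partial S$ has holonomy group $\Pi$. Since $\rho'$ reverses the orientation of $S$, we have $H_{2}(Y_{\Pi},B\Pi;\ZZ)=\ZZ/2$. A pillow contains two copies of $S$, so its class in this group is zero. Hence the class of the sphere in $\pi_{2}\cZ=H_{2}(\tilde\cZ;\ZZ)$ comes from $H_{2}(B\Pi;\ZZ)$. The group $\Pi$ is conjugate in $SO(5)$ to a subgroup of each $G_{i}$, so we can move this cycle across the walls to $Y_{0}$. By Proposition~\ref{p-lift}, it comes from $H_{2}(T;\ZZ)=\pi_{2}T$. This proves the claim.

Therefore $m_{0}\xi$ comes from $\pi_{3}F'$. The corresponding rational number is the value of $p_{1}$ on the top cell of $Q\cup_{\partial K}K$, for the bundle which is $TK\oplus\RR$ on $K$. It equals the integral over $K$ of the Pontryagin form of any connection on $TK$ that extends the linear connection of the development on $\partial K$.

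We choose this connection piece by piece. Between $x=1$ and the last cap, take a connection which is pulled back from $\Sigma$ in an invariant frame. On the last cap take the product connection. Neither contributes to the integral. Over $x\leq1$, write $TK=\nu\oplus\RR^{2}$, where $\nu$ is tangent to the $(x,\theta)$-discs and $\RR^{2}$ is spanned by $\partial_{r}$ and $\partial_{\phi}-\tau\partial_{\theta}$. On $\nu$, in the frame $(\partial_{x},a^{-1}\partial_{\theta})$, take the connection form
$$
\varpi=a'(x)\,(d\theta+\tau\,d\phi)\,.
$$
It defines a smooth connection across $x=0$, and it vanishes for $x\geq1$. For $|r|\geq r_{0}$ this connection is pulled back from the disc. We can deform it there to the connection of the pillow, through connections pulled back from a three-manifold, with no contribution to the integral. The torus $\TT$ has coordinate area $2\pi^{2}/\tau_{0}$, so the total is
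$$
\frac{1}{4\pi^{2}}\int d\varpi\wedge d\varpi\,=\,\pm\frac{1}{4\pi^{2}}\cdot\frac{2\pi^{2}}{\tau_{0}}\int_{0}^{1}\big(a'^{2}\big)'dx\int_{\RR}\tau'\,dr\,=\,\pm1\,.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
We may assume that $M$ is connected. Let $\ZZ^{w}$ be its orientation sheaf. The class $p_{1}(M)$ is Poincar\'e dual to an element of $H_{1}(M;\ZZ^{w})$, and every such element is represented by an embedded orientation-preserving loop. In the non-orientable case this holds because the first homology of the orientation cover maps onto $H_{1}(M;\ZZ^{w})$. So there is a tubular neighbourhood $U=D^{4}\times\SS^{1}\subset M$ whose Thom class $u_{U}\in H^{4}(M;\ZZ)$ equals $p_{1}(M)$. Trivialize $TM$ over $U$ by the product structure. Formal structures over subsets of $U$ are then maps to $F$.

Prescribe a lift to $T'$ over $\partial U$ by composing the projection to $\SS^{3}$ with an element $k\in\QQ=\pi_{3}F'$. Since $\dim M=5$, the only obstruction to extending this lift over $M\setminus U$ lies in
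$$
H^{4}(M\setminus\operatorname{int}U,\partial U;\QQ)\cong H^{4}(M,U;\QQ)\cong H^{4}(M;\QQ)\,.
$$
It equals $p_{1}(M)\pm k\,u_{U}$, so it vanishes for one of the values $k=\pm1$. By~\eqref{e-j} and Lemma~\ref{l-charge}, we obtain a formal structure on $M\setminus\operatorname{int}U$ whose boundary value is $\pm m_{0}\xi$, composed with the projection.

By Lemma~\ref{l-weights}, this class is a finite sum $\sum_{l}\epsilon_{l}\,m_{\lambda_{l}}\xi$, with $\epsilon_{l}=\pm1$ and $\lambda_{l}>0$. Choose disjoint balls $D_{l}$ in the interior of $D^{4}$. Identify $D_{l}\times\SS^{1}$ with $K\times\SS^{1}$, rescaled by $\lambda_{l}$. If $\epsilon_{l}=-1$, reverse the orientations of both factors in this identification. This reflects the boundary sphere and changes the trivialization only by a constant rotation, so it changes the sign of the class.

By Lemma~\ref{l-circle}, the formal structure given by the block on $\partial D_{l}\times\SS^{1}$ is homotopic to $\epsilon_{l}\,m_{\lambda_{l}}\xi$, composed with the projection. These classes add up to the class on $\partial D^{4}$. Hence the formal structures on all the boundary components extend over $(D^{4}\setminus\bigcup_{l}\operatorname{int}D_{l})\times\SS^{1}$. We now have a formal structure on
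$$
X=M\setminus\bigcup_{l}\operatorname{int}D_{l}\times\SS^{1}\,,
$$
which near $\partial X$ comes from the developments of the blocks. Proposition~\ref{p-real} extends the metrics of the blocks to a smooth metric on $M$ which is laminar on $X$. By Lemma~\ref{l-sol}, this metric satisfies~\eqref{e-lanczos} everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-dense}]
Again assume that $M$ is connected. The solution $g_{1}$ just constructed contains a Euclidean ball $B$. Rescale $g_{1}$ so that its total volume is less than $\eps/2$. After pulling it back by a diffeomorphism, we may assume that $M\setminus B$ has $g$-volume less than $\eps/4$. Choose finitely many disjoint closed Euclidean balls $B_{l}\subset B$ which cover $B$ up to a set of $g$-volume less than $\eps/4$. Take them so small that on each of them $|h_{l}-g|_{g}<\eps$, for some metric $h_{l}$ with constant coefficients in the Euclidean coordinates of $B$.

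Diagonalize $h_{l}$ with respect to $g_{1}$. As in Lemma~\ref{l-ambient}, we pass from $g_{1}$ to $h_{l}$ through a laminar metric, by stretching one coordinate at a time across five shells just inside $\partial B_{l}$. The coefficients of this metric are bounded independently of the thickness of the shells. So the shells can be taken to have total volume less than $\eps/2$ for both $g$ and the new metric $g'$. Outside the $B_{l}$ we keep $g'=g_{1}$. Then $g'$ solves~\eqref{e-lanczos} and has the required properties.
\end{proof}

\end{document}
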